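\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{{\bf Universal dynamics of steady water waves with vorticity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Steady two-dimensional gravity waves with vorticity are studied as a dynamical system whose time is the horizontal coordinate. Near any stream whose dispersion equation has $N\geq2$ roots, a H\"older-small change of the vorticity produces waves whose return map approximates any given symplectic map of a ball in $\R^{2N-2}$. A generic smooth vorticity does this for all symplectic maps in all dimensions, and its waves contain an exact suspension of every hyperbolic set.
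\end{abstract}

\section{Introduction}

The classical theory of steady waves with vorticity, from Dubreil-Jacotin \cite{DJ} to Constantin and Strauss \cite{CS}, produces symmetric waves that rise and fall once in each period. How much more complicated can a steady wave be? At small amplitude the answer depends on the number $N$ of roots of the dispersion equation, which may exceed one for streams with critical layers. Ehrnstr\"om, Escher and Wahl\'en \cite{EEW} constructed waves with two modes, and Ehrnstr\"om and Wahl\'en \cite{EW} waves with three. Kozlov and Lokharu \cite{KL1} obtained any number of modes by treating the vorticity function itself as a parameter. All these waves are even and periodic. Later Kozlov and Lokharu \cite{KL2} showed that small waves are the orbits of a Hamiltonian system with $N$ degrees of freedom, and deduced that most of them are non-symmetric when $N\geq2$. Non-symmetric periodic waves with concentrated vortices were found recently by Wang, Yan and Zhou \cite{WYZ}, and spatially quasi-periodic flows between rigid walls were constructed in \cite{FMM}. The dynamical viewpoint on steady waves, with its expectation of chaotic profiles, is discussed in \cite{BM}.

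These works leave open which dynamics can occur. One might expect strong restrictions, since the Hamiltonian is a function of $2N$ variables, whereas the vorticity is a function of one. Fixing the flow force and passing to a transversal section gives a return map in dimension $2N-2$. We prove that, up to an arbitrarily small error in $C^m$, \emph{every} symplectic map in this dimension is such a return map (Theorem \ref{Th1}). This holds near every stream with $N\geq2$ roots. Apart from a constant factor close to one, the vorticity has to be changed only on a short interval of values which the stream does not attain. It follows that one fixed vorticity, and indeed a generic one, approximates all symplectic maps in all dimensions as the Bernoulli constant varies (Theorem \ref{Th2}). For hyperbolic dynamics the realization is exact: every horseshoe, solenoid or Anosov diffeomorphism occurs, after suspension, as the action of horizontal translations on a compact set of steady waves (Corollary \ref{Cor}). The change of vorticity in Theorem \ref{Th1} is smooth, but it is small only in $C^\alpha$ with $\alpha<1/2$. We do not know whether it can be made small in stronger norms.

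This notion of universality is that of Turaev \cite{Tu}; see also \cite{GT}. It was established for particle paths of three-dimensional Beltrami fields in \cite{BFP}, and in a weaker form for models of celestial mechanics in \cite{GM}. Here it concerns the set of solutions of a fixed free-boundary problem, and in that respect our result is closer to Pol\'a\v cik's realization theorems for parabolic equations \cite{Po}, where the nonlinearity may depend on the space variables.

The proof concentrates the perturbation twice. First, a change of the vorticity near a critical value of the stream function acts, in the limit, as a nonlinearity supported on the critical levels. (A perturbation concentrated in a critical layer was used by Lin and Zeng \cite{LZ} to produce a linear point potential.) Second, we take a bimodal wave with a long period, containing $L$ eddies on the lowest critical level. The stream function has different values at their centres, so a single function of one variable can act on the eddies separately. Each selected eddy gives the mode amplitudes a prescribed kick of size $1/L$, and the kicks compose to the required map.

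Sect.~2 contains the equations and the definition of the return map. In Sect.~3 we choose the wave numbers and show that the available kicks generate all symplectic maps. The main results are stated at the beginning of Sect.~4. The problem is reduced to a finite-dimensional system in Sect.~4.1--4.3, the kicks are constructed in Sect.~4.4, and the proofs are completed in Sect.~4.5 and 4.6.

\section{Statement of the Problem}

The water occupies the region $0<y<\eta(x)$, $x\in\R$, and has velocity $(\psi_y,-\psi_x)$ in the frame of the wave. There is no surface tension. Given a vorticity $\omega\in C^\infty(\R)$ and a Bernoulli constant $r$, the equations are
\begin{equation}\label{WW}
\begin{aligned}
&\Delta\psi+\omega(\psi)=0 &&\text{for } 0<y<\eta(x),\\
&\psi=0 &&\text{on } y=0,\\
&\psi=1,\quad |\nabla\psi|^2+2g\eta=3r &&\text{on } y=\eta(x).
\end{aligned}
\end{equation}
In the units of \cite{KL1} one has $g=1$, and the main results refer to this value. In the proofs we let $g$ vary. Stretching both coordinates by $g^{1/3}$ changes the data according to
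\begin{equation}\label{scal}
(\omega,g,r)\mapsto(g^{-2/3}\omega,\,1,\,g^{-2/3}r).
\end{equation}

A \emph{wave} is a smooth solution of \eqref{WW}, defined for all $x\in\R$, with $\psi$, $\eta$ and $1/\eta$ bounded. We extend $\psi$ by $1$ above the surface and give the set of waves the topology of locally uniform convergence. If $\Omega'=\omega$, then the flow force
\begin{equation}\label{FF}
\mathcal S=\int_0^{\eta(x)}\Big[\frac{\psi_y^2-\psi_x^2}{2}-\Omega(\psi)+\Omega(1)-gy+\frac{3r}{2}\Big]dy
\end{equation}
is constant on every $x$-interval where \eqref{WW} holds.

\subsection{Stream solutions and the dispersion equation}

By a \emph{stream solution} for $\omega_0\in C^\infty(\R)$ we mean a pair $(u,d)$ with $d>0$ and
\[
u''+\omega_0(u)=0,\qquad u(0)=0,\quad u(d)=1,\quad u'(d)\neq0.
\]
It solves \eqref{WW} for any $g$, with $3r=u'(d)^2+2gd$. Linearization at the stream and separation of variables give the dispersion equation
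\begin{equation}\label{SL}
-\phi''-\omega_0'(u)\phi=\mu\phi,\qquad \phi(0)=0,\quad \phi'(d)=\kappa\phi(d),
\end{equation}
where $\kappa=g/u'(d)^2-\omega_0(1)/u'(d)$. Its quadratic form is
\[
\mathcal B(\phi)=\int_0^d\big(\phi'^2-\omega_0'(u)\phi^2\big)dz-\kappa\phi(d)^2 .
\]
Let $\mu_1<\mu_2<\dots$ be the eigenvalues and $\phi_j$ the eigenfunctions, normalized in $L^2(0,d)$ with $\phi_j'(0)>0$. If exactly $N$ eigenvalues are negative, we write $\mu_j=-k_j^2$ for $j\le N$ and call $k_1>\dots>k_N>0$ the \emph{roots} of the dispersion equation.

\begin{lemma}\label{Lcrit}
Let $N\geq2$. Then $u'$ has a first zero $z_1$ in $(0,d)$, and $\phi_j(z_1)>0$ for $j\leq N$. The value $s_*=u(z_1)$ is the maximum or the minimum of $u$. It is attained at finitely many points $z_1<\dots<z_M$, all in $(0,d)$, and $\omega_0(s_*)\neq0$.
\end{lemma}

\begin{proof}
The function $u'$ is a nontrivial solution of the differential equation in \eqref{SL} with $\mu=0$. By Sturm's comparison theorem it vanishes strictly between $0$ and any positive zero of $\phi_j$, $j\leq N$. As $\phi_2$ has a zero in $(0,d)$, the first assertion follows. Next, $\omega_0(s_*)\neq0$ because $u$ is not constant. The first integral of the stream equation shows that $u'=0$ wherever $u=s_*$. These points are therefore strict extrema of the same type, and $u$ does not cross the level $s_*$. Finally, $u(0)\neq s_*$ by monotonicity on $[0,z_1]$, and $u(d)\neq s_*$ since $u'(d)\ne0$.
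\end{proof}

We shall assume that $s_*$ is the maximum, so that $a=\omega_0(s_*)/2>0$. In the other case one replaces $\psi$ by $-\psi$ and $\omega(s)$ by $-\omega(-s)$. This changes the surface value of $\psi$ to $-1$, which is immaterial below.

\subsection{Sections and return maps}

We identify $\R^{2n}$ with $\C^n$, with inner product $\langle\xi,\xi'\rangle=\re\sum\bar\xi_j\xi_j'$ and symplectic form $\langle\I\xi,\xi'\rangle$. The closed unit ball is denoted by $B$. A \emph{symplectic embedding of $B$} is a smooth symplectic embedding of a neighbourhood of $B$ into $\C^n$.

Fix $\omega$ and $r$. A \emph{$C^m$-section} is a continuous family of waves $W_\xi=(\psi_\xi,\eta_\xi)$ with a common flow force, indexed by an open ball $B'\supset B$, such that:
\begin{itemize}
\item[(i)] $\xi\mapsto\eta_\xi|_{[-1,1]}$ is a $C^m$-embedding of $B'$ into $C([-1,1])$;
\item[(ii)] for each $\xi\in B$ there is a smallest $T(\xi)>0$ for which the horizontal translate of $W_\xi$ by $T(\xi)$ belongs to the family,
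\[
W_\xi(\cdot+T(\xi))=W_{P(\xi)},
\]
and the maps $T$ and $P:B\to B'$ are of class $C^m$.
\end{itemize}
We call $P$ the \emph{return map}.

\section{Wave numbers and shears}

Fix a stream solution which has $N=n+1\geq2$ roots for $g=1$. Coordinates in $\C^n$ are numbered from $2$ to $N$. For $p=1,\dots,M$ put
\[
c^p=\big(k_j^{-1/2}\phi_j(z_p)\big)_{j=1}^N,\qquad c=c^1,\qquad \tau=\frac{2\pi}{k_1},\qquad \alpha_j=k_j\tau .
\]
These quantities depend on $g$. Note that $c_j>0$, $c_1^p>0$, and $\alpha_j\in(0,2\pi)$ for $j\geq2$.

\begin{proposition}\label{Pg}
There are values $g_\infty$ arbitrarily close to $1$ at which $\mu_N<0<\mu_{N+1}$, the number $\alpha_2/\pi$ is irrational, and
\begin{equation}\label{gen}
\alpha_j+\alpha_{j'}\neq2\pi\ \ (j,j'\geq2),\qquad \sum_{j=2}^Nc_j^2\sin\alpha_j\neq0,\qquad c_1^p\neq c_1\ \ (p\geq2).
\end{equation}
Moreover, for a sequence of integers $L\to\infty$ there are $g_L=g_\infty+O(L^{-2})$ such that $\alpha_2(g_L)=2\pi L'/L$ with an integer $L'$ prime to $L$, and the matrices $\operatorname{diag}(\e^{\I L\alpha_j(g_L)})_{j=2}^N$ converge to a limit $R_\infty$.
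\end{proposition}

\begin{proof}
The eigenvalues and eigenfunctions are analytic in $g$, and $d\mu_j/d\kappa=-\phi_j(d)^2<0$. Hence $\mu_1,\dots,\mu_N$ are negative on an interval $(1-\epsilon,\infty)$, while $\mu_{N+1}>0$ for $g<1$. As $g\to\infty$ we have $\mu_1\to-\infty$, whereas $\mu_2$ stays above the first Dirichlet eigenvalue. Thus $\alpha_j\to0+$ for $2\le j\le N$, and $\phi_1$ becomes convex and increasing. So \eqref{gen} holds for large $g$, and $\alpha_2$ is not constant. By analyticity, \eqref{gen} and $d\alpha_2/dg\neq0$ hold outside a discrete set. Choose $g_\infty<1$ outside this set with $\alpha_2/\pi$ irrational, let $L'/L$ be the continued fraction convergents of $\alpha_2(g_\infty)/2\pi$, and pass to a subsequence.
\end{proof}

For a vector $E$ and a smooth real function $f$, the \emph{shear}
\[
S_{E,f}(\xi)=\xi+\I f(\langle E,\xi\rangle)E
\]
is the time-one map of a Hamiltonian depending only on $\langle E,\xi\rangle$. The eddies will produce shears along the vectors
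\[
E_h=\big(c_j\e^{-\I\alpha_j(h+1/2)}\big)_{j=2}^N\Big|_{g=g_\infty},\qquad h=0,\dots,2n-1 .
\]
Approximation by shears in arbitrary directions is well known; see \cite{Fo,Tu}. We need to know that these $2n$ directions are enough.

\begin{proposition}\label{Pshear}
For any $m$, every symplectic embedding of $B$ is a limit in $C^m(B)$ of finite compositions of shears $S_{E_h,f}$ with $f\in C_0^\infty(\R)$.
\end{proposition}

\begin{proof}
The functions $f$ can be cut off at the end, so we allow all smooth $f$. Let $\mathcal A$ be the set of vectors $E$ such that every shear along $E$ is a finite composition of shears along the $E_h$. It is invariant under real scalar multiples. Conjugating a shear along $E'$ by a linear shear along $E$ gives a shear along $E'-t\langle\I E,E'\rangle E$, where $t\in\R$ is arbitrary. Hence, if $E,E'\in\mathcal A$ and $\langle\I E,E'\rangle\neq0$, then $E'+\R E\subset\mathcal A$.

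By \eqref{gen}, $\langle\I E_h,E_{h+1}\rangle=-\sum_{j\ge2} c_j^2\sin\alpha_j\neq0$. It follows by induction that $\mathcal A$ contains a dense subset of the real span of $E_0,\dots,E_h$. Again by \eqref{gen}, the $2n$ numbers $\e^{\pm\I\alpha_j}$ are distinct, so a Vandermonde determinant shows that the $E_h$ form a real basis. Thus $\mathcal A$ is dense in $\C^n$. Consequently every real polynomial is a linear combination of powers of forms $\langle E,\xi\rangle$ with $E\in\mathcal A$.

A symplectic embedding $\Phi$ is joined to $D\Phi(0)$ by the embeddings
\[
\xi\mapsto t^{-1}\big(\Phi(t\xi)-\Phi(0)\big)+t\Phi(0),
\]
and then to the identity in the linear symplectic group. The images of a ball are simply connected, so this isotopy is generated by a time-dependent Hamiltonian. Approximate it on a compact set, with $m+1$ derivatives, by a polynomial. Split the polynomial into powers as above and apply the Lie--Trotter formula, which converges in $C^m(B)$.
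\end{proof}

Both concentration steps rest on Abel's integral equation.

\begin{lemma}\label{Label}
Let $f\in C_0^\infty(t_0,\infty)$ and $R>t_0$. There is $\gamma\in C_0^\infty(t_0,\infty)$ such that
\[
\int_\R\gamma(t)\,dt=0,\qquad \int_\R\gamma(t-s^2)\,ds=f(t)\quad\text{for } t\leq R .
\]
\end{lemma}

\begin{proof}
The function $\gamma(t)=\pi^{-1}\int_\R f'(t-s^2)\,ds$ vanishes to the left of the support of $f$. It satisfies the second identity for all $t$, as one sees in polar coordinates. For $t\leq R$ that identity does not involve the values of $\gamma$ on $(R,\infty)$, so we may change them to obtain compact support and zero integral.
\end{proof}

\section{Universality of steady waves}

The space $C^\infty(\R)$ carries its usual Fr\'echet topology of convergence of all derivatives on compact sets.

\begin{theorem}\label{Th1}
Let $(u,d)$ be a stream solution for $\omega_0\in C^\infty(\R)$, with Bernoulli constant $r_0$, whose dispersion equation has $N=n+1\geq2$ roots. Let $\Phi$ be a symplectic embedding of $B\subset\C^n$, and let $m\geq1$, $0<\alpha<1/2$ and $\varepsilon>0$. Then there are numbers $\lambda$, $r$ and a function $\omega_1\in C_0^\infty(s_*-\varepsilon,s_*+\varepsilon)$, vanishing on the range of $u$, such that
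\[
|\lambda-1|+|r-r_0|+\|\omega_1\|_{C^\alpha}<\varepsilon
\]
and problem \eqref{WW} with $\omega=\lambda(\omega_0+\omega_1)$ has a $C^m$-section whose return map satisfies
\begin{equation}\label{approx}
\|P-\Phi\|_{C^m(B)}<\varepsilon .
\end{equation}
The waves of the section satisfy $|\eta_\xi-d|<\varepsilon$ on $\R$ and, for some $t>0$,
\begin{equation}\label{profile}
\Big\|\frac{\eta_\xi(x)-\eta_0(x)}{t}-\sum_{j=2}^NA_j\re\big(\xi_j\e^{\I k_jx}\big)\Big\|_{C^m(B';\,C([-1,1]))}<\varepsilon,
\end{equation}
where the real numbers $A_j\neq0$ depend only on the stream. Such a section exists, with the same $r$, for every vorticity in a neighbourhood of $\omega$ in $C^\infty(\R)$.
\end{theorem}

By \eqref{profile}, the coordinates $\xi_j$ are the complex amplitudes of $N-1$ modes riding on the wave $\eta_0$. The theorem says that the law by which these amplitudes change, after a large number of crests, can be prescribed.

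\begin{theorem}\label{Th2}
There is a dense $G_\delta$ set $\mathcal U\subset C^\infty(\R)$ with the following property. Let $\omega\in\mathcal U$. For all $n,m\geq1$, $\varepsilon>0$ and every symplectic embedding $\Phi$ of $B\subset\C^n$ there is $r$ such that \eqref{WW} has a $C^m$-section satisfying \eqref{approx}.
\end{theorem}

\begin{corollary}\label{Cor}
Let $\omega\in\mathcal U$, and let $\Xi$ be a compact hyperbolic invariant set of a smooth diffeomorphism $\varphi$ of a closed manifold. For some $r$ there is a compact translation-invariant set of waves, all with the same flow force, on which the translation flow is topologically conjugate to a suspension of $\varphi|_\Xi$ with a continuous positive roof function.
\end{corollary}

In the proof of Theorem \ref{Th1} we fix $m$ and a value $g_\infty$ from Proposition \ref{Pg}. Until the last step, $g$ lies in a small neighbourhood of $g_\infty$ and $3r=u'(d)^2+2gd$. The estimates of Sect.~4.1--4.3 are uniform in such $g$.

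\subsection{Functional-analytic setup}

Choose $z_M<d_0<d_1<d$ with $u'\neq0$ on $[d_1,d]$. Let $\chi(z)\in[0,1]$ be smooth, equal to $0$ near $[0,d_1]$ and to $1$ near $d$. For small $\delta>0$ we look for a wave in the form
\begin{equation}\label{ansatz}
\psi\Big(x,\,z-\delta\frac{\chi v}{u'}\Big)=u(z)+\delta(1-\chi)v,\qquad \eta(x)=d-\delta\frac{v(x,d)}{u'(d)},
\end{equation}
where $v=v(x,z)$ is defined for $0\leq z\leq d$. The condition $\psi=1$ on the surface then holds automatically, and $\psi=u+\delta v$ to first order. The equations for $v$ will have the form
\begin{equation}\label{lin}
\Delta v+\omega_0'(u)v=f_0+\partial_zf_1,\qquad v|_{z=0}=0,\qquad (v_z-\kappa v-f_2)|_{z=d}=0 .
\end{equation}

Put $I_t=(t-1,t+1)$. For an interval $I$ let $\X(I)$ be the space of functions vanishing at $z=0$ with finite norm
\[
\|v\|_{\X(I)}^4=\int_I\int_0^d\big(v^4+|\nabla v|^4\big)\,dz\,dx+\int_I\int_{d_1}^d|\nabla^2v|^4\,dz\,dx .
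\]
Such functions belong to $C^{1/2}$, and to $C^{1,1/2}$ for $z\geq d_1$. Let $\Y(I)$ be the space of triples $F=(f_0,f_1,f_2)$ with $f_0,f_1\in L^4(I\times(0,d))$, $f_1=0$ for $z>d_0$, and $f_2\in W^{1,4}(I\times(d_1,d))$. The spaces $\X_\beta$ and $\Y_\beta$ on the whole strip have the norms
\[
\|v\|_\beta=\sup_t\e^{-\beta|t|}\|v\|_{\X(I_t)},\qquad \|F\|_\beta=\sup_t\e^{-\beta|t|}\|F\|_{\Y(I_t)} .
\]

Let $G\in C_0^\infty(1/2,3/2)$ and $R_0>0$; both will be specified later. Take $R_1>1$ larger than the maximum norm of every $v$ with $\|v\|_{\X(I_0)}\leq2R_0$. Let $\gamma_0$ be given by Lemma \ref{Label} for $f=G'$, $t_0=1/2$, $R=R_1$, and define
\begin{equation}\label{om1}
\omega_1(s)=(a\delta)^{1/2}\,\gamma_0\Big(\frac{s-s_*}{\delta}\Big).
\end{equation}
For fixed $G$ this function is supported in $(s_*,s_*+C\delta)$, and $\|\omega_1\|_{C^\alpha}\leq C\delta^{1/2-\alpha}$.

\begin{lemma}\label{Llayer}
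For $\omega=\omega_0+\omega_1$ and small $\delta$, substitution \eqref{ansatz} turns \eqref{WW} into \eqref{lin} with $F=\NN_0(v)+\mathcal R_\delta(v)$, where
\[
\NN_0(v)=\Big(0,\ \sum_{p=1}^MG'(v(x,z_p))\,\mathbf 1_{\{z<z_p\}},\ 0\Big).
\]
The operator $\mathcal R_\delta$ is local in $x$ and maps the ball $\|v\|_{\X(I_t)}\leq2R_0$ smoothly into $\Y(I_t)$. For fixed $G$, it and each of its derivatives tend to zero uniformly on this ball as $\delta\to0$.
\end{lemma}

\begin{proof}
First omit $\omega_1$. The transformed equation is semilinear for $z<d_1$. For $z>d_1$ it is quasilinear, with coefficients that are smooth functions of $(z,\delta v,\delta\nabla v)$. The Bernoulli condition is given by a smooth function of the same variables. Since $W^{1,4}$ is an algebra of bounded functions, these expressions are smooth maps of $\delta v\in\X(I_t)$. Their linear parts give the left-hand sides in \eqref{lin}. After division by $\delta$, the remainders $f_0$ and $f_2$ are $O(\delta)$ with all derivatives.

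The term $\omega_1(\psi)$ vanishes unless $|z-z_p|\leq C\delta^{1/2}$ for some $p$. It contributes
\[
f_1(x,z)=\delta^{-1}\int_z^{d_0}\omega_1(u+\delta v)\,dz'\qquad(z<d_0).
\]
In the $p$th layer put $z'=z_p+(\delta/a)^{1/2}s$. Then $(u-s_*)/\delta=-s^2+O(\delta^{1/2})$ and $v=v(x,z_p)+O(\delta^{1/4})$. The integral across the layer is therefore
\[
\int_\R\gamma_0\big(v(x,z_p)-s^2\big)\,ds+O(\delta^{1/4})=G'(v(x,z_p))+O(\delta^{1/4}),
\]
and integrals across part of the layer are bounded. So $f_1$ differs from the middle component of $\NN_0(v)$ by $O(\delta^{1/8})$ in $L^4$. For the $j$th derivative one repeats this calculation with $\gamma_0^{(j)}$ multiplied by $j$ functions from $\X(I_t)\subset C^{1/2}$.
\end{proof}

Thus the limit equation as $\delta\to0$ is linear except on the lines $z=z_p$, across which $v_z$ jumps by $-G'(v)$.

\subsection{Spectral decomposition}

Write $v=\sum_{j=1}^Nv_j(x)\phi_j(z)+\tilde v$, where $\tilde v(x,\cdot)$ is orthogonal to $\phi_1,\dots,\phi_N$, and put
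\[
q_j=k_j^{1/2}v_j-\I k_j^{-1/2}v_j',\qquad \K=\operatorname{diag}(k_1,\dots,k_N).
\]
Testing \eqref{lin} with $\phi_j$ gives
\begin{equation}\label{ode}
q'=\I\K q-\I\hat F,\qquad k_j^{1/2}\hat F_j=\int_0^d(f_0\phi_j-f_1\phi_j')\,dz-f_2(x,d)\phi_j(d).
\end{equation}
For $q\in\C^N$ let $\mathcal Eq=\sum_jk_j^{-1/2}\re(q_j\e^{\I k_jx})\phi_j(z)$ be the corresponding linear wave.

\begin{lemma}\label{Llin}
There is $\beta_0>0$ such that for $0<\beta\leq\beta_0$, $F\in\Y_\beta$ and $q\in\C^N$, problem \eqref{lin} has a unique solution $v\in\X_\beta$ with $q(0)=q$. It has the form $v=\mathcal Eq+\mathcal KF$, where $\mathcal K$ is linear, and
\[
\|\mathcal KF\|_\beta\leq C\beta^{-1}\|F\|_\beta,\qquad \|\tilde v\|_0\leq C\|F\|_0 .
\]
\end{lemma}

\begin{proof}
Equation \eqref{ode} is solved by variation of constants. Since $\mu_{N+1}>0$, the form $\iint\tilde v_x^2+\int\mathcal B(\tilde v)\,dx$ is coercive on the $H^1$ functions that vanish at $z=0$ and are orthogonal to $\phi_1,\dots,\phi_N$. For $F$ supported in $I_t$, the Lax--Milgram lemma gives $\tilde v$. Multiplication by a function of $x$ preserves the orthogonality. Testing with truncations of $\e^{4\beta_0|x-t|}\tilde v$, for small $\beta_0$, we find
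\[
\|\tilde v\|_{H^1(I_{t'}\times(0,d))}\leq C\e^{-2\beta_0|t-t'|}\|F\|_{\Y(I_t)} .
\]
The function $\tilde v$ solves \eqref{lin} with $f_0$ replaced by $f_0-\sum k_j^{1/2}\hat F_j\phi_j$. The local $W^{1,4}$ estimate for data in divergence form, and the $W^{2,4}$ estimate \cite{ADN} in the region $z>d_0$, give the same bound in $\X(I_{t'})$. A partition of unity in $x$ proves existence and both inequalities. For uniqueness, the coefficients of a homogeneous solution with $j>N$ satisfy $v_j''=\mu_jv_j$, so they vanish if $\beta_0^2<\mu_{N+1}$.
\end{proof}

\subsection{The reduction to a finite-dimensional system}

We use the centre manifold method \cite{Ki,Mi,VG}, with a cut-off in the manner of Faye and Scheel \cite{FS}. A proof is included because the limit $\delta\to0$ is singular. Take $\chi_1\in C_0^\infty(-1,1)$ with integral one, and a smooth $\chi_2$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\delta>0$ put
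\[
\NN_\delta(v)=\NN_0(v)+\int_\R\chi_1(\cdot-t)\,\chi_2\big(R_0^{-4}\|v\|^4_{\X(I_t)}\big)\,\mathcal R_\delta(v)\,dt .
\]
This operator commutes with translations. It agrees with $\NN_0+\mathcal R_\delta$ at $x$ if $\|v\|_{\X(I_t)}\leq R_0$ for $|t-x|\leq1$. From now on $\beta=\beta_0/(m+2)$.

\begin{theorem}\label{Tred}
There are $\varepsilon_0,C_*>0$, independent of $R_0$, such that the following holds if $\|G\|_{C^2}\leq\varepsilon_0$ and $\delta\geq0$ is small, depending on $G$ and $R_0$. For every $q\in\C^N$ the equation
\begin{equation}\label{fix}
v=\mathcal Eq+\mathcal K\NN_\delta(v)
\end{equation}
has a unique solution $v_\delta(q)\in\X_\beta$. Moreover:
\begin{itemize}
\item[(i)] $v_\delta:\C^N\to\X_{\beta_0}$ is of class $C^{m+1}$. Its $j$th derivative, $j\ge1$, lies in $\X_{j\beta}$ and is found by differentiating \eqref{fix}. As $\delta\to0$, $v_\delta-v_0\to0$ in $C^{m+1}$.
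\item[(ii)] Let $\Lambda_\delta^xq$ be the coordinate $q(x)$ of $v_\delta(q)$. Then $v_\delta(q)(\cdot+x)=v_\delta(\Lambda^x_\delta q)$, and $\Lambda_\delta^x$ is the flow of a $C^m$ vector field. These fields converge locally in $C^m$ to the field for $\delta=0$.
\item[(iii)] $\|v_\delta(q)\|_{\X(I_t)}\leq C_*(1+|\Lambda^x_\delta q|)$ whenever $|t-x|\leq4$.
\end{itemize}
\end{theorem}

\begin{proof}
The restriction of $\NN_\delta(v)$ to $I_t$ is a smooth function of the restriction of $v$ to $(t-3,t+3)$. By Lemma \ref{Llayer}, it and each of its derivatives are bounded uniformly in $v$ and $\delta$. The bounds of order zero and one are at most $C\varepsilon_0+o(1)$ as $\delta\to0$. Hence the right-hand side of \eqref{fix} is a contraction in each of $\X_\beta,\X_{2\beta},\dots,\X_{\beta_0}$. This gives $v_\delta(q)$, and $\|v_\delta(q)-v_0(q)\|_\beta\to0$ uniformly in $q$. Assertion (iii) follows from \eqref{ode} and the last inequality of Lemma \ref{Llin}.

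Fix $q$ and let $v=v_\delta(q)$. Expanding \eqref{fix} formally at $q+\dot q$ defines homogeneous polynomials $v^{(j)}(\dot q)$ of degree $j\le m+1$ with values in $\X_{j\beta}$. Each step requires only the inversion of $\mathrm{id}-\mathcal KD\NN_\delta(v)$. On $I_t$, the function $\NN_\delta(v+\sum v^{(j)}(\dot q))$ differs from its Taylor polynomial of degree $m+1$ in $\dot q$ by at most $C(|\dot q|\e^{\beta|t|})^{m+2}$. This is Taylor's formula if $|\dot q|\e^{\beta|t|}\leq1$, and otherwise it follows from the boundedness of $\NN_\delta$. The contraction property in $\X_{\beta_0}$ now yields
\[
\Big\|v_\delta(q+\dot q)-v-\sum_{j=1}^{m+1}v^{(j)}(\dot q)\Big\|_{\beta_0}\leq C|\dot q|^{m+2},
\]
uniformly in $q$ and $\delta$. By the converse of Taylor's theorem \cite{AR}, $v_\delta$ is of class $C^{m+1}$, with uniformly Lipschitz derivatives. Interpolation with the uniform convergence proves (i).

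The translation identity follows from uniqueness, so $\Lambda^x_\delta$ is a continuous flow. By \eqref{ode} and H\"older's inequality, $|D\Lambda^x_\delta-\mathrm{id}|\leq C|x|^{3/4}$ for $|x|\le1$. Hence, for a small fixed $x_1>0$, the map $\mathcal M=\int_0^{x_1}\Lambda_\delta^x\,dx$ is a local $C^{m+1}$-diffeomorphism. The identity $\mathcal M(\Lambda^t_\delta q)=\int_t^{t+x_1}\Lambda^x_\delta q\,dx$ shows that the flow is differentiable in $t$, with generator $(D\mathcal M)^{-1}(\Lambda^{x_1}_\delta-\mathrm{id})$. Now (ii) follows from (i).
\end{proof}

Next we remove the cut-off. Put
\[
H(q)=\frac12\sum_{j=1}^Nk_j|q_j|^2,\qquad H_0=1+\Big(\frac{k_1}{c_1^2}+\frac{k_2}{c_2^2}\Big)\Big|_{g=g_\infty},\qquad U=\{H<H_0+2\},
\]
and fix $R_0>C_*(1+\sup_U|q|)$.

\begin{proposition}\label{Pff}
Decrease $\varepsilon_0$ if necessary and let $\delta>0$ be small. If $H(q)\leq H_0$, then $v_\delta(q)$ defines a wave through \eqref{ansatz}, and different $q$ give different waves. The flow force of this wave is $\mathcal S_0-\delta^2Q_\delta(q)$, where $\mathcal S_0$ is that of the stream. As $\delta\to0$, $Q_\delta$ converges in $C^m(U)$ to
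\begin{equation}\label{Q0}
Q_0(q)=\frac12\int_{-1}^1\Big[H(q(x))+\frac12\int_0^d\tilde v_x^2\,dz-\frac12\mathcal B(\tilde v)+\sum_pG(v(x,z_p))\Big]dx,
\end{equation}
where $v=v_0(q)$.
\end{proposition}

\begin{proof}
Write \eqref{FF} in the variables \eqref{ansatz} and average over $x\in I_0$. Without $\omega_1$, the result is a smooth functional of $\delta v\in\X(I_0)$. If the term with $\psi_x^2$ is also omitted, the first variation of \eqref{FF} at fixed $x$ is
\[
-\int_0^\eta\big(\psi_{yy}+\omega_0(\psi)\big)\dot\psi\,dy-\frac12\big(\psi_y^2+2g\eta-3r\big)\big|_{y=\eta}\,\dot\eta .
\]
It vanishes at the stream, and the second variation there is $\mathcal B(v)$. The term with $\psi_x^2$ contributes $-\frac12\delta^2\int v_x^2\,dz+O(\delta^3)$. By the calculation in Lemma \ref{Llayer}, the primitive of $\omega_1$ contributes $-\delta^2(\sum_pG(v(x,z_p))+o(1))$. All remainders are small together with their derivatives in $v$. We define $Q_\delta(q)$ by equating the average at $v=v_\delta(q)$ to $\mathcal S_0-\delta^2Q_\delta(q)$. The spectral decomposition and Theorem \ref{Tred}(i) then give \eqref{Q0}.

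For small $\varepsilon_0$ and $\delta$ we have $|Q_\delta-H|<1/2$ on $U$. As long as $\Lambda^x_\delta q\in U$, the cut-off is inactive near $I_x$, by Theorem \ref{Tred}(iii). There $v_\delta(q)$ solves the exact equations and is smooth by elliptic regularity, so $Q_\delta(\Lambda^x_\delta q)$ is constant. Therefore $H(\Lambda_\delta^xq)<H_0+1$, and the orbit never leaves $U$.

Finally, $\psi_y=u'+O(\delta)$ where $\chi\neq0$. The first relation in \eqref{ansatz} is thus strictly monotone in $\delta v$, and the wave determines $v$ and hence $q$.
\end{proof}

\subsection{The limit problem}

In this subsection $\delta=0$. By Proposition \ref{Pshear} we can fix
\[
\Psi=S_J\circ\dots\circ S_1,\qquad S_\sigma=S_{E_{h_\sigma},f_\sigma},\quad f_\sigma\in C_0^\infty(\R),
\]
with $\|R_\infty\Psi-\Phi\|_{C^m(B)}<\varepsilon/2$. Replacing each $E_h$ by $\hat E_h=(-c_1,E_h)$ gives a composition $\hat\Psi$ of shears of $\C^N$. The map $\hat\Psi$ preserves $\re w_1$, and on the hyperplane $\re w_1=0$ it acts on $(w_2,\dots,w_N)$ as $\Psi$. Choose $R_2>3+\sum_\sigma|\hat E_{h_\sigma}|\max|f_\sigma|$. Let $\gamma_\sigma$ be given by Lemma \ref{Label} for $f=f_\sigma$ and a fixed $R>|c|R_2$.

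Let $b>0$ be small, and take $g=g_L$ and
\[
\rho=L^{-3/2},\qquad \nu=L^{-1/4}.
\]
Constants in $O(b)$ are independent of $b$ and $L$. Other constants may depend on $b$ but not on $L$, and $o(1)$ refers to $L\to\infty$ with $b$ fixed.

\medskip\noindent{\it The reference wave.} Put
\[
q_*=\Big(-\frac1{c_1},\ \frac{b}{c_2}\e^{\I\pi/(2L)},\ 0,\dots,0\Big),\qquad e_p(x)=\e^{-\I\K x}c^p .
\]
The trace of $\mathcal Eq$ on $z=z_p$ is $\langle e_p(x),q\rangle$. The traces $Y_p=\langle e_p,q_*\rangle$ of the reference wave have period $L\tau$, and
\[
Y_1(x)=-\cos k_1x+b\cos\Big(k_2x+\frac\pi{2L}\Big).
\]
On the cell $[l\tau,(l+1)\tau]$ the function $Y_1$ has a unique maximum point $x_l=(l+\frac12)\tau+O(b)$, and $Y_1''\leq-1/C$ wherever $Y_1\geq1/2$. Put $s_l=Y_1(x_l)$ and $a_l=-Y_1''(x_l)/2$. Then $s_l=s(\theta_l)$, where
\[
s(\theta)=\max_{|t|\leq\tau/2}\big[\cos k_1t+b\cos(k_2t+\theta)\big],\qquad \theta_l=\frac{(4lL'+2L'+1)\pi}{2L}.
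\]
The function $s$ is even and $2\pi$-periodic. The maximizer $t(\theta)$ vanishes at $0$ and $\pi$, and $t'=O(b)$. Hence
\begin{equation}\label{sprime}
s'(\theta)=-b\sin(k_2t(\theta)+\theta)=-b\,(1+O(b))\sin\theta .
\end{equation}
For $p\geq2$ we have $Y_p=-(c_1^p/c_1)\cos k_1x+O(b)$, with $0<c_1^p/c_1\neq1$. So $Y_p$ either avoids a fixed neighbourhood of $1$ or crosses it with $|Y_p'|\geq1/C$, away from the ends of the cells.

\medskip\noindent{\it The active cells.} Divide $\{0,\dots,L-1\}$ into $J$ consecutive blocks of length at least $\lfloor L/J\rfloor$. An index $l$ in the block $\sigma=\sigma(l)$ is called \emph{active} if
\[
\big|\e^{\I\alpha_j(g_\infty)(l-h_\sigma)}-1\big|<b,\qquad j=2,\dots,N .
\]
A rotation of a torus returns to any neighbourhood of the identity with bounded gaps. Each block therefore contains at least $L/C$ active indices. For active $l$ let $\zeta_l$ be the reciprocal of the number of active indices in its block, and put $\zeta_l=0$ otherwise. Since $g_L-g_\infty=O(L^{-2})$,
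\begin{equation}\label{dir}
e_1(x_l)=\hat E_{h_{\sigma(l)}}+O(b)+o(1)\qquad\text{for active } l .
\end{equation}
Similarly, $\theta_l=\alpha_2(g_\infty)(h_\sigma+\frac12)+O(b)+o(1)$ modulo $2\pi$. As $\alpha_2(g_\infty)/\pi$ is irrational, $|\sin\theta_l|\geq1/C$ for active $l$.

The integers $4lL'+2L'+1$, $0\leq l<L$, are odd, congruent modulo $4$ and distinct modulo $4L$. The $2L$ angles $\pm\theta_l$ are therefore at mutual distance at least $\pi/L$ on the circle. On $[0,\pi]$ one has $|\cos\theta-\cos\theta'|\geq\pi^{-1}|\theta-\theta'|\sin\theta$. Together with \eqref{sprime} this gives
\begin{equation}\label{sep}
|s_l-s_{l'}|\geq\frac1{CL}\qquad\text{if $l'$ is active and } l\not\equiv l'\pmod L .
\end{equation}

We now define $G$ as the compactly supported primitive of
\begin{equation}\label{G}
G'(s)=\rho^{1/2}\sum_{l=0}^{L-1}\zeta_l\,a_l^{1/2}\,\gamma_{\sigma(l)}\Big(\frac{s-s_l}{\rho}\Big).
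\end{equation}
It exists because each $\gamma_\sigma$ has zero integral. By \eqref{sep} the terms are supported in disjoint intervals of length $O(\rho)$ in $(1/2,3/2)$. Hence $\Gamma(t)=\rho^{-1}G'(\rho t)$ satisfies
\begin{equation}\label{Gam}
|\Gamma^{(j)}|\leq C_jL^{-1}\rho^{-1/2}=C_j\nu\quad(j\geq0),\qquad\text{and}\qquad |G|\leq C\rho^2\nu .
\end{equation}
In particular $\|G\|_{C^2}\leq C\nu$, so Theorem \ref{Tred} applies for large $L$.

\begin{lemma}\label{Lmeas}
For $R\geq1$ and any $t$ and $p$, the set of $x\in I_t$ such that $|Y_p(x)-s_{l'}|\leq R\rho$ for some active $l'$ has measure at most $CR\nu^2$.
\end{lemma}

\begin{proof}
Note that $\nu^2=L\rho$. We may assume that $R\rho$ is small, since otherwise the bound is trivial. For $p\geq2$ each $l'$ contributes at most $CR\rho$. For $p=1$, its contribution in the cell $l$ is at most $CR\rho\,(R\rho+|s_l-s_{l'}|)^{-1/2}$. By \eqref{sep} the sum over $l'$ is at most
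\[
C(R\rho)^{1/2}+CR\rho\sum_{j=1}^L(L/j)^{1/2}\leq CR\nu^2.\qedhere
\]
\end{proof}

Write an orbit of $\Lambda_0^x$ as
\[
q(x)=\e^{\I\K x}\big(q_*+\rho w(x)\big).
\]
The next lemma says that one cell produces one kick.

\begin{lemma}\label{Lcell}
For $0\leq l<L$, the map $w(l\tau)\mapsto w((l+1)\tau)$ has the form
\[
w\mapsto w+\I\zeta_l\,f_{\sigma(l)}\big(\langle e_1(x_l),w\rangle\big)\,e_1(x_l)+O(L^{-9/8})
\]
in $C^m(|w|\leq R_2)$, uniformly in $l$.
\end{lemma}

\begin{proof}
In this proof the weights and the initial condition in $\mathcal K$ are centred at $x=l\tau$. Write the solution with $w(l\tau)=w$ as $v=\mathcal E(q_*+\rho w)+\rho V$. Then
\begin{equation}\label{V}
\begin{gathered}
V=\mathcal K\Big(0,\sum_p\Gamma_p\mathbf 1_{\{z<z_p\}},0\Big),\qquad w'(x)=\I\sum_p\Gamma_p(x)e_p(x),\\
\Gamma_p(x)=\Gamma\big(\rho^{-1}Y_p(x)+\langle e_p(x),w\rangle+V(x,z_p)\big).
\end{gathered}
\end{equation}

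We first show that $V$ may be dropped from $\Gamma_p$. When the equation for $V$ is differentiated in $w$, every term on the right contains a derivative of $\Gamma$. By \eqref{Gam} and induction,
\begin{equation}\label{crude}
\|V\|_\beta\leq C\nu,\qquad \|\partial_w^jV\|_{j\beta}\leq C\nu\quad(1\leq j\leq m),
\end{equation}
for all $w\in\C^N$. For $|w|\leq R_2$ it follows that $\Gamma_p$ and its $w$-derivatives vanish unless $Y_p(x)$ lies within $C\rho\,\e^{\beta|x-l\tau|}$ of an active value. Lemma \ref{Lmeas} then gives
\[
\|\partial_w^j\Gamma_p\|_{L^4(I_t)}\leq C\nu^{3/2}\e^{(j+1)\beta|t-l\tau|},\qquad 0\leq j\leq m .
\]
Inserting this in \eqref{V}, we obtain $\|\partial_w^jV\|_{(j+1)\beta}\leq C\nu^{3/2}$. Thus dropping $V$ changes $\Gamma_p$ and its $w$-derivatives on the cell by $O(\nu\cdot\nu^{3/2})$, and only on a set of measure $O(\nu^2)$. The resulting error in the map is $O(\nu^{9/2})=O(L^{-9/8})$.

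It remains to evaluate, for each $p$ and each active $l'$, the integral
\begin{equation}\label{int}
\zeta_{l'}\Big(\frac{a_{l'}}{\rho}\Big)^{1/2}\int_{l\tau}^{(l+1)\tau}\gamma_{\sigma(l')}\Big(\frac{Z-s_{l'}}{\rho}\Big)e_p\,dx,\qquad Z=Y_p+\rho\langle e_p,w\rangle .
\end{equation}
The integrand vanishes near the ends of the cell.

Let $p=1$ and $l'=l$. The substitution $x=x_l+(\rho/a_l)^{1/2}s$ turns \eqref{int} into
\[
\zeta_l\Big[\int_\R\gamma_{\sigma(l)}\big(\langle e_1(x_l),w\rangle-s^2\big)\,ds\ e_1(x_l)+O(\rho^{1/2})\Big].
\]
By the choice of $\gamma_\sigma$ this gives the stated kick, with error $O(L^{-7/4})$ in $C^m$.

Let $p=1$ and $l'\neq l$. By \eqref{sep} the integral vanishes unless $D=s_l-s_{l'}\geq1/(CL)$. On the support of the integrand, which has length $O(\rho D^{-1/2})$, we have $|Z_x|\geq D^{1/2}/C$ and $(e_1/Z_x)_x=O(D^{-1})$. The primitive of $\gamma_\sigma$ has compact support, so one integration by parts bounds \eqref{int} by $CL^{-1}(\rho/D)^{3/2}$. Differentiation of \eqref{int} in $w$ only replaces $\gamma_\sigma$ by its derivatives and adds smooth bounded factors, so the bound holds in $C^m$. By \eqref{sep}, the sum over $l'$ is at most $CL^{-1}(\rho L)^{3/2}=CL^{-7/4}$.

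For $p\geq2$ the same argument applies with $D=1$, and the sum over $l'$ is $O(\rho^{3/2})$.
\end{proof}

Now compose the $L$ maps. By \eqref{dir} and Lemma \ref{Lcell}, the $l$th map differs in $C^m$ from the shear along $\hat E_{h_\sigma}$ with function $\zeta_lf_\sigma$ by $\zeta_l(O(b)+o(1))+O(L^{-9/8})$. These errors add up to $O(b)+o(1)$. The shears of one block belong to a one-parameter group, and their weights $\zeta_l$ add up to one. We apply the discrete Gronwall inequality to the maps and their derivatives. By the choice of $R_2$, orbits starting in $|w|\leq2$ remain in $|w|\leq R_2$. Since $\e^{\I\K L\tau}q_*=q_*$, we conclude that
\begin{equation}\label{period}
\Lambda_0^{L\tau}(q_*+\rho w)=q_*+\rho\big[\operatorname{diag}(1,R_\infty)\hat\Psi(w)+O(b)+o(1)\big]
\end{equation}
in $C^m(|w|\leq2)$. By \eqref{Gam} and \eqref{V}, the same orbits satisfy
\begin{equation}\label{tube}
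|q(x)-\e^{\I\K x}q_*|\leq C\rho\qquad\text{for } 0\leq x\leq L\tau+1 .
\end{equation}

\subsection{The return map and the proof of Theorem \ref{Th1}}

We may assume that $\varepsilon$ is small. The remaining parameters are chosen in the order $b$, $L$, $\delta$. Once $L$ is fixed, so are $G$ and $\rho$. By Theorem \ref{Tred} and Proposition \ref{Pff}, the errors caused by $\delta>0$ can then be made as small as we wish in the variables $w$. We include them in $o(1)$. In particular, \eqref{period} and \eqref{tube} hold for $\Lambda_\delta^x$.

\medskip\noindent{\it The section.} Let $B'$ be an open ball containing $B$ and the unit neighbourhood of $\Phi(B)$. By \eqref{Q0}, \eqref{Gam} and \eqref{crude}, we have $Q_0(q_*+\rho w)=H(q_*+\rho w)+O(\rho\nu)$ in $C^m$ on bounded sets of $w$. Hence
\[
\rho^{-1}\big[Q_\delta(q_*+\rho w)-H(q_*)\big]=-\frac{k_1}{c_1}\re w_1+O(b)+o(1).
\]
For each $\xi\in B'$ there is therefore a unique real $w_1(\xi)\in(-1,1)$ such that
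\[
q_\xi=q_*+\rho\,(w_1(\xi),\xi)\qquad\text{satisfies}\qquad Q_\delta(q_\xi)=H(q_*).
\]
Moreover $w_1=O(b)+o(1)$ in $C^m(B')$. Since $H(q_\xi)\leq H_0$, Proposition \ref{Pff} gives a continuous family of waves $W_\xi$ with a common flow force. The translate $W_\xi(\cdot+x)$ equals $W_{\xi'}$ exactly when $\Lambda_\delta^xq_\xi=q_{\xi'}$.

\medskip\noindent{\it The return.} For $\xi\in B$, formula \eqref{period} gives $\Lambda_\delta^{L\tau}q_\xi=q_*+\rho\hat w(\xi)$. Here $\hat w$ is bounded in $C^m$ independently of $b$ and $L$, and
\[
\re\hat w_1=O(b)+o(1),\qquad (\hat w_2,\dots,\hat w_N)=R_\infty\Psi(\xi)+O(b)+o(1).
\]
For $\delta=0$ and $q$ near $q_*$, the values $v(0,z_p)=\langle c^p,q\rangle+O(\rho\nu)$ are negative. They lie outside the support of $G$, so the reduced vector field there is exactly $\I\K q$. By Theorem \ref{Tred}(ii), the orbit crosses the hyperplane $\im q_1=0$ transversally at
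\[
T(\xi)=L\tau+\rho\Big(\frac{c_1}{k_1}\im\hat w_1+o(1)\Big).
\]
As the last $n$ coordinates of $q_*$ are $O(b)$, this adjustment of the time changes $\re\hat w_1$ and $\hat w_2,\dots,\hat w_N$ by $O(b)+o(1)$ in $C^m$. The function $Q_\delta$ is conserved. By the uniqueness of $w_1$, the crossing point is $q_{P(\xi)}$, where
\[
P=R_\infty\Psi+O(b)+o(1)\qquad\text{in } C^m(B).
\]
This proves \eqref{approx}.

To see that the return is the first one, suppose that $\Lambda^x_\delta q_\xi=q_{\xi'}$ with $0\leq x\leq T(\xi)$. The first coordinate in \eqref{tube} gives $x=l\tau+O(\rho)$ for an integer $l$. The second gives $|\e^{2\pi\I lL'/L}-1|\leq C\rho$. Since $\rho L\to0$ and $L'$ is prime to $L$, we have $l=0$ or $l=L$. By transversality, $x=0$ or $x=T(\xi)$.

\medskip\noindent{\it The profiles.} By \eqref{ansatz} and \eqref{crude},
\[
\frac{\eta_\xi(x)-\eta_0(x)}{\delta\rho}=-\sum_{j=2}^N\frac{\phi_j(d)}{k_j^{1/2}u'(d)}\re\big(\xi_j\e^{\I k_jx}\big)+O(b)+o(1)
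\]
in $C^m(B';C([-2,2]))$, and $\eta_\xi-d=O(\delta)$ on $\R$. Let $A_j$ be the coefficient of $\re(\xi_j\e^{\I k_jx})$ at $g=1$. It is nonzero, because $\phi_j(d)=0$ would imply $\phi_j'(d)=0$.

We return to $g=1$ by \eqref{scal}, so that $\lambda=g_L^{-2/3}$. If $g_\infty$ was chosen close enough to $1$, we obtain \eqref{profile} and the required bounds on $\lambda$, $r$ and $\eta_\xi$. The linear map of $\xi$ in \eqref{profile} is injective, so for small $\varepsilon$ the map $\xi\mapsto\eta_\xi|_{[-1,1]}$ is an embedding. The assertions about $\omega_1$ follow from \eqref{om1}.

\medskip\noindent{\it Nearby vorticities.} Keep all parameters fixed and add a function $\omega_2$ to $\omega_0+\omega_1$. This adds the term $-\delta^{-1}\omega_2(u+\delta(1-\chi)v)$ to $f_0$, which we include in $\mathcal R_\delta$, and a similar term to $Q_\delta$. Both tend to zero with all derivatives as $\omega_2\to0$ in $C^\infty(\R)$. The proofs above use only the smallness of $\mathcal R_\delta$ and of $Q_\delta-Q_0$, with finitely many derivatives, and so they remain valid. Theorem \ref{Th1} is proved. \qed

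\subsection{Generic vorticities and hyperbolic sets}

\begin{proof}[Proof of Theorem \ref{Th2}]
Fix $n$, $m$, $\varepsilon$ and $\Phi$. Let $\mathcal O$ be the interior of the set of vorticities which have, for some $r$, a $C^m$-section satisfying \eqref{approx}. We claim that $\mathcal O$ is dense.

The functions $\omega_0$ with $\omega_0(s)=s$ for large $|s|$ are dense in $C^\infty(\R)$. For such a function let $u$ solve $u''+\omega_0(u)=0$ with $u(0)=0$ and $u'(0)=A$. As $A\to\infty$, $u/A\to\sin z$ in $C^1$ on bounded intervals. Hence there is $d\to(n+1)\pi$ with $u(d)=1$ and $|u'(d)|\to\infty$. For this stream $\kappa\to0$, and $\omega_0'(u)-1$ is bounded and supported on a set of measure $O(1/A)$. By the minimax principle,
\[
\mu_j\to\Big(\frac{j-1/2}{n+1}\Big)^2-1 .
\]
So for large $A$ the dispersion equation has exactly $n+1$ roots, and $s_*\to\infty$. Theorem \ref{Th1} gives an element of $\mathcal O$ which equals $\lambda\omega_0$ on any prescribed compact set, with $\lambda$ as close to $1$ as we wish. This proves the claim.

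The symplectic embeddings of $B$ form a separable subset of $C^m(B)$. Let $\mathcal U$ be the intersection of the sets $\mathcal O$ over all $n$, $m$, rational $\varepsilon>0$, and $\Phi$ in a countable dense family. Baire's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Embed the manifold in some $\R^\ell$, and extend $\varphi$ and $\varphi^{-1}$ to smooth maps $F_+$ and $F_-$ of $\R^\ell$. The map
\[
(X,X')\mapsto\big(X'+F_+(X),\ X-F_-(X'+F_+(X))\big)
\]
is a diffeomorphism of $\R^{2\ell}$ which sends $(X,0)$ to $(\varphi(X),0)$ for $X$ in the manifold. Compose it with a diffeomorphism that fixes the manifold pointwise and strongly contracts its normal directions. Then $\Xi\times\{0\}$ is a hyperbolic set of the composition. Its copy in the zero section is a hyperbolic set of the cotangent lift, which is symplectic. After conjugation by a dilation we obtain a symplectic embedding $\Phi$ of $B$ with a hyperbolic set in the interior of $B$, on which $\Phi$ is conjugate to $\varphi|_\Xi$.

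Hyperbolic sets are structurally stable \cite[Theorem 18.2.1]{KH}: every $P$ sufficiently $C^1$-close to $\Phi$ has a compact invariant set $\Xi'\subset B$ on which it is topologically conjugate to $\varphi|_\Xi$. Take such a return map from Theorem \ref{Th2}. Then $(\xi,x)\mapsto W_\xi(\cdot+x)$ defines a continuous map from the suspension of $P|_{\Xi'}$ with roof $T$ into the set of waves, and this map commutes with the flows. It is injective because $T$ is the first return time. By compactness it is a homeomorphism onto its image.
\end{proof}

The last paragraph applies equally to the sections of Theorem \ref{Th1}. Every hyperbolic set of a symplectic diffeomorphism of $\R^{2N-2}$ is therefore realized exactly by small waves near any stream with $N$ roots, after a H\"older-small change of the vorticity. For $N=2$ this already includes Smale's horseshoe.

\end{document}
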